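\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}(\kappa,\tau)}
\newcommand{\Nil}{\mathrm{Nil}_3}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\numberwithin{equation}{section}

\title[Killing multigraphs in Heisenberg space]{Stable surfaces and the Bernstein problem for Killing multigraphs in Heisenberg space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A10, 53C42, 49Q05}
\keywords{Heisenberg space, Bernstein problem, Killing multigraphs, stable surfaces, area-minimizing surfaces}

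\begin{document}

\begin{abstract}
We classify the complete constant mean curvature surfaces of the Riemannian Heisenberg space that are transverse to a Killing field. They are vertical planes or entire vertical minimal graphs, and they are explicit when the field is not vertical. This solves the Bernstein problem for horizontal graphs, whose solution was known for parabolic surfaces. We also prove that vertical planes and entire vertical minimal graphs are the only properly embedded area-minimizing surfaces. Both results depend on a classification of the complete stable surfaces whose area grows with an exponent smaller than four.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Heisenberg space} $\Nil$ is $\R^3$ with the homogeneous Riemannian metric
\begin{equation}\label{metric}
dx^2+dy^2+\Big(dz+\tfrac12(y\,dx-x\,dy)\Big)^2 .
\end{equation}
Its Killing fields are the linear combinations of
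\[
F_1=\partial_x+\tfrac y2\,\partial_z,\qquad F_2=\partial_y-\tfrac x2\,\partial_z,\qquad \xi=\partial_z,\qquad F_4=-y\,\partial_x+x\,\partial_y .
\]
In this paper surfaces are connected, immersed, oriented and without boundary, and $N$ denotes the unit normal. An \emph{$H$-surface} is a surface of constant mean curvature $H$. Given a Killing field $X$, a surface is an \emph{$X$-multigraph} if it is transverse to $X$. It is an \emph{entire $X$-graph} if, in addition, it meets each orbit of $X$ exactly once. For $X=\xi$ we speak of \emph{vertical} graphs and multigraphs. A \emph{vertical plane} is the preimage of a line under $(x,y,z)\mapsto(x,y)$.

The entire vertical minimal graphs were classified by Fern\'andez and Mira \cite{FM} in terms of holomorphic quadratic differentials, and they form an infinite-dimensional family. Daniel and Hauswirth \cite{DH} showed that every complete vertical minimal multigraph belongs to it. Since $\Nil$ is not isotropic, these theorems say nothing about the other Killing fields. The first case to consider is that of the horizontal translations generated by $F_1$.

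\medskip
\noindent{\bf Horizontal Bernstein problem:} \emph{Find all entire minimal $F_1$-graphs in $\Nil$.}
\medskip

Manzano, P\'erez and Rodr\'iguez \cite{MPR} solved this problem under the additional hypothesis that the surface is conformally parabolic. In view of \cite{DH}, and of the Hoffman--Osserman--Schoen theorem in $\R^3$ \cite{HOS}, it is natural to ask for more.

\medskip
\noindent{\bf Bernstein problem for Killing multigraphs:} \emph{Find all complete $H$-surfaces in $\Nil$ that are transverse to some Killing field.}
\medskip

Killing multigraphs of constant mean curvature are stable. Daniel, Meeks and Rosenberg \cite{DMR} conjectured that every complete stable minimal surface in $\Nil$ is a vertical plane or an entire vertical graph. There is a corresponding conjecture for $H$-surfaces with $4H^2+\kappa\ge0$ in the homogeneous spaces $\E$; see \cite{MPR,MePR}. For $\kappa\le 0$ these spaces are $\Nil=\mathbb E(0,\frac12)$, $\mathbb H^2\times\R=\mathbb E(-1,0)$ and $\widetilde{\rm SL}_2(\R)$, up to scaling. The conjecture is known when $3H^2+\kappa>\tau^2$ \cite{Ro}, and slightly beyond this range \cite{MePR}, but this does not reach the critical case $4H^2+\kappa=0$. It is also known for parabolic surfaces \cite{MPR}, and hence for surfaces of quadratic area growth.

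Parabolicity is a serious restriction here. The natural area bound for a minimizing surface in $\Nil$ is cubic (see \cite{MN} for the area growth of graphs), and the minimal graph $z=0$ has cubic growth and is not parabolic. In Section \ref{sec:stable} we go past cubic growth (Theorem \ref{th:stable}):

\medskip
\noindent{\bf Theorem A:} \emph{Let $\Sigma$ be a complete stable $H$-surface in $\E$, with $\kappa\le0$, $(\kappa,\tau)\neq(0,0)$ and $4H^2+\kappa\ge0$. Assume that the intrinsic balls of radius $R$ around some point have area $O(R^\alpha)$, with $\alpha<4$. Then $4H^2+\kappa=0$, and $\Sigma$ is an entire vertical graph or a vertical cylinder over a curve of geodesic curvature $2H$.}
\medskip

A properly embedded surface is \emph{area-minimizing} if each of its compact pieces has least area among the oriented surfaces with the same boundary. Theorem A determines these surfaces with no further hypothesis (Corollary \ref{cor:min}):

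\medskip
\noindent{\bf Theorem B:} \emph{The properly embedded area-minimizing surfaces of $\Nil$ are exactly the vertical planes and the entire vertical minimal graphs.}
\medskip

In Sections \ref{sec:hor} and \ref{sec:bern} we solve the two Bernstein problems above. Up to an isometry and a constant factor, a non-zero Killing field is $\xi$, $F_1$ or $F_4+a\xi$ with $a\in\R$. Put
\[
h(y)=\int_0^y\sqrt{1+s^2}\,ds .
\]
We prove (Theorem \ref{th:killing}):

\medskip
\noindent{\bf Theorem C:} \emph{Let $\Sigma$ be a complete $H$-surface in $\Nil$ transverse to a Killing field $X$. Then $H=0$, and $\Sigma$ is a vertical plane or an entire vertical graph. Moreover:}
\begin{enumerate}
\item \emph{If $X=F_1$, then $\Sigma$ is a vertical plane $x=ay+b$ or one of the graphs}
\begin{equation}\label{examples}
z=\frac{xy}{2}-cx+a\,h(y-c)+b,\qquad a,b,c\in\R,\quad c\ne0 .
\end{equation}
\item \emph{If $X=F_4+a\xi$, then $a\neq0$ and $\Sigma$ is one of the surfaces $z={\rm const}$.}
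\end{enumerate}
\medskip

The plan of the proof is taken from the work of Fern\'andez, G\'alvez and Mira \cite{FGM} on Weingarten multigraphs in $\R^3$. They keep from the equation only an inequality, the quasiconformality of the Gauss map, and use it at the places where the surface is almost vertical. A continuation argument, which originates in Hauswirth, Rosenberg and Spruck \cite{HRS}, then turns a complete multigraph of bounded curvature into a graph over a plane, a half-plane or a strip. They conclude by an estimate of L.~Simon for graphs.

We run this continuation argument in the orbit space of $F_1$, which has a flat structure whose lines are the invariant minimal surfaces. Simon's estimate has no counterpart in $\Nil$, and Theorem A takes its place. To prove Theorem A we again keep only inequalities. They say that the gradient of the angle function $\nu=\langle N,\xi\rangle$ controls the deviation of $\Sigma$ from a vertical cylinder, much as it controls the second fundamental form of a surface of $\R^3$ with quasiconformal Gauss map. Stability is used only in the region where $\nu$ is small, and it makes the integral of $\nu^2$ smaller than the area by almost two powers of the radius.

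In the coordinates $(x,y,\zeta)$, with $\zeta=z-xy/2$, we have $F_1=\partial_x$. Applied to the graphs $x=f(y,\zeta)$, Theorem C reads as follows.

\medskip
\noindent{\bf Corollary:} \emph{The smooth solutions on $\R^2$ of the horizontal minimal graph equation}
\[
\partial_y\Big(\frac{f_y}{W}\Big)+\partial_\zeta\Big(\frac{y+(1+y^2)f_\zeta}{W}\Big)=0,\qquad W=\sqrt{(1+yf_\zeta)^2+f_y^2+f_\zeta^2},
\]
\emph{are $f=ay+b$ and $f=\big(a\,h(y-c)+b-\zeta\big)/c$, where $a,b,c\in\R$ and $c\neq0$.}
\medskip

We do not prove the conjecture of \cite{DMR} for arbitrary stable surfaces. By Theorem A and Lemma \ref{lem:cal}, it is now equivalent to a cubic bound for their area growth.

\section{Constant mean curvature surfaces and Killing fields}\label{sec:prel}

\subsection{Killing fields and invariant surfaces}\label{sec:inv}

In the coordinates $(x,y,\zeta)$, the metric \eqref{metric} is
\[
dx^2+dy^2+(d\zeta+y\,dx)^2,
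\]
and $F_1=\partial_x$, $\xi=\partial_\zeta$. The map
\begin{equation}\label{iso}
(x,y,\zeta)\mapsto(x,\,y-c,\,\zeta+cx)
\end{equation}
is an isometry that takes $F_1-c\xi$ to $F_1$. Every Killing field projects to a Killing field of the Euclidean $(x,y)$-plane, and every motion of this plane lifts to an isometry of $\Nil$. This gives the normal forms $\xi$, $F_1$, $F_4+a\xi$ of the introduction. Each of them satisfies
\begin{equation}\label{normX}
|X|\le C(1+x^2+y^2).
\end{equation}

The $F_1$-invariant surface generated by a curve $(y(s),\zeta(s))$ has area element
\[
\sqrt{(1+y^2)y'^2+\zeta'^2}\;ds\,dx .
\]
So it is minimal if and only if the curve is a geodesic of the metric $(1+y^2)dy^2+d\zeta^2$; this is the reduction of \cite{HL}, and the resulting surfaces were found in \cite{FMP}. This metric is Euclidean in the coordinates
\[
w=\pi(x,y,\zeta):=(h(y),\zeta)\in\R^2 .
\]
Thus, in the global coordinates $(w,x)\in\R^2\times\R$ of $\Nil$, \emph{the complete minimal surfaces tangent to $F_1$ are the sets $\ell\times\R$, where $\ell\subset\R^2$ is a straight line}. They are the vertical planes $y={\rm const}$ and the entire vertical graphs $\zeta=a\,h(y)+b$.

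\subsection{An area bound}

For $R\ge2$, let $Q_R=\{x^2+y^2\le R^2,\ |z|\le R^2\}$. Along a unit speed curve issuing from the origin we have $x^2+y^2\le s^2$ and $|z'|\le1+s/2$. Hence $Q_R$ contains the ball of radius $R$ centered at the origin. A direct computation gives
\begin{equation}\label{box}
\Area(\partial Q_R)\le CR^3,\qquad {\rm Vol}(Q_R)=2\pi R^4 .
\end{equation}

\begin{lemma}\label{lem:cal}
Let $U\subset\Nil$ be a closed domain with smooth, possibly empty, boundary. Let $t$ be a smooth function on $U$ without critical points, whose level sets are minimal. Then
\[
\Area(\{t=0\}\cap Q_R)\le\Area(\partial Q_R)+\Area(\partial U\cap Q_R).
\]
\end{lemma}

\begin{proof}
The unit field $\nabla t/|\nabla t|$ has zero divergence. Apply the divergence theorem to it on $\{t<0\}\cap Q_R$.
\end{proof}

\subsection{The Jacobi operator and the angle function}\label{sec:angle}

Here, and in Section \ref{sec:stable}, the ambient space is $\E$ with $\kappa\le0$ and $(\kappa,\tau)\neq(0,0)$. It is a Riemannian fibration, with bundle curvature $\tau$, over the simply connected complete surface of curvature $\kappa$. The fibers are the orbits of a unit Killing field $\xi$, and they are not compact. After scaling, we assume that
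\[
4\tau^2-\kappa=1,
\]
as is the case for \eqref{metric}. Then (see \cite{Da})
\begin{equation}\label{ambient}
\overline\nabla_Y\xi=\tau\,Y\times\xi,\qquad \Ric(N,N)=\kappa-2\tau^2+\langle N,\xi\rangle^2\quad\text{for } |N|=1 .
\end{equation}

Let $\Sigma$ be an $H$-surface with shape operator $S$. Its \emph{Jacobi operator} is
\[
L=\Delta+P,\qquad P=|S|^2+\Ric(N,N).
\]
The surface, or the operator, is \emph{stable} if $\int P\psi^2\le\int|\nabla\psi|^2$ for all compactly supported Lipschitz functions $\psi$. The existence of a positive solution of $Lu=0$ implies stability, and the converse holds if $\Sigma$ is complete and non-compact \cite{FS}. For each Killing field $X$ we have $L\langle X,N\rangle=0$. In particular, the \emph{angle function} $\nu=\langle N,\xi\rangle$ satisfies $L\nu=0$.

\begin{lemma}\label{lem:ineq}
If $4H^2+\kappa\ge0$, there is a continuous function $\omega\ge0$ on $\Sigma$, determined by the principal curvatures, such that
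\begin{equation}\label{ineq}
|\nabla\nu|^2\ge\omega^2(1-\nu^2),\qquad P\ge2\omega^2-2\omega+\nu^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $S=H\,{\rm Id}+S_0$, and let $\pm k$, with $k\ge0$, be the eigenvalues of $S_0$. Put $\mu=\sqrt{H^2+\tau^2}$ and $\omega=|k-\mu|$. Since $4\mu^2-1=4H^2+\kappa$, we have $2\mu\ge1$.

Let $T=\xi-\nu N$, so that $|T|^2=1-\nu^2$. By \eqref{ambient},
\[
\nabla\nu=-S_0T-(H\,T+\tau\,N\times T).
\]
The two terms have lengths $k|T|$ and $\mu|T|$, and the first inequality follows. Also by \eqref{ambient},
\begin{equation}\label{P}
P=2k^2+2\mu^2-1+\nu^2=\omega^2+(k+\mu)^2-1+\nu^2 .
\end{equation}
Now $k+\mu\ge2\mu-\omega\ge1-\omega$ and $k+\mu\ge\omega>\omega-1$. So $(k+\mu)^2\ge(1-\omega)^2$, which gives the second inequality.
\end{proof}

We will use the following known theorem. It was proved in \cite{HRS,ER} for $\mathbb H^2\times\R$ and in \cite{DH} for minimal surfaces in $\Nil$. For the general case, see \cite{DHM,MR}.

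\begin{theorem}\label{th:known}
Let $\Sigma$ be a complete $H$-surface in $\E$, with $4H^2+\kappa\ge0$, whose angle function has no zeros. Then $4H^2+\kappa=0$ and $\Sigma$ is an entire vertical graph.
\end{theorem}

\begin{lemma}\label{lem:dich}
Let $\Sigma$ be a complete stable $H$-surface with $4H^2+\kappa\ge0$. Assume that $\nu$ vanishes either everywhere or nowhere. Then $4H^2+\kappa=0$, and $\Sigma$ is a vertical cylinder or an entire vertical graph. In $\Nil$, this means that $H=0$ and that $\Sigma$ is a vertical plane or an entire vertical graph.
\end{lemma}

\begin{proof}
By Theorem \ref{th:known} we may assume $\nu\equiv0$. Then $\Sigma$ is a vertical cylinder over a curve of geodesic curvature $2H$, and it is flat. By \eqref{ineq} we have $\omega=0$, and so $P=4H^2+\kappa$ by \eqref{P}. The bottom of the spectrum of a complete flat surface is zero. Hence stability forces $P\le0$.
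\end{proof}

\subsection{Limits of Killing multigraphs}\label{sec:limits}

Let $\Sigma$ be a complete $H$-surface in $\Nil$, and let $X$ be a Killing field with flow $\varphi_t$. Assume that
\[
u:=\langle X,N\rangle>0 .
\]
Then $\Sigma$ is stable. By the curvature estimate of Rosenberg, Souam and Toubiana \cite{RST}, a complete stable $H$-surface in a complete $3$-manifold of bounded sectional curvature has bounded second fundamental form. So $\Sigma$ is, around each point, a graph of uniform size over its tangent plane, with uniform bounds on all derivatives.

\begin{lemma}\label{lem:limit}
Let $p_j\in\Sigma$ and $t_j\in\R$ be such that $\varphi_{t_j}(p_j)$ is bounded and $u(p_j)\to0$. Then a subsequence of the immersions $\varphi_{t_j}|_\Sigma$, pointed at $p_j$, converges smoothly to a complete $H$-surface $\Sigma_\infty$. This surface is everywhere tangent to $X$, and it carries a positive solution of its Jacobi equation.
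\end{lemma}

\begin{proof}
The convergence follows from the uniform bounds above. As $\varphi_t$ preserves $X$, the function $\langle X,N\rangle$ on $\Sigma_\infty$ is non-negative and vanishes at the base point. It is identically zero by the strong maximum principle. By the Harnack inequality, a subsequence of $u/u(p_j)$ converges to a positive solution on $\Sigma_\infty$.
\end{proof}

\section{Stable surfaces with less than quartic area growth}\label{sec:stable}

The goal of this section is the next result. We write $B_R$ for the intrinsic ball of radius $R$ around a fixed point.

\begin{theorem}\label{th:stable}
Let $\Sigma$ be a complete stable $H$-surface in $\E$, with $4H^2+\kappa\ge0$. Assume that $\Area(B_R)=O(R^\alpha)$ for some $\alpha<4$. Then $4H^2+\kappa=0$, and $\Sigma$ is a vertical cylinder or an entire vertical graph. Moreover, $\nu/u$ is constant for every positive solution $u$ of $Lu=0$.
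\end{theorem}

\begin{proof}
Suppose that $\Sigma$ is compact. By stability, $\nu$ is zero or a first eigenfunction of $L$. So Lemma \ref{lem:dich} applies, and it shows that $\Sigma$ is not compact, a contradiction. Therefore a positive solution $u$ exists. By Lemma \ref{lem:ineq} and Theorem \ref{th:abstract} below, $\nu/u$ is constant for any such $u$. We conclude by Lemma \ref{lem:dich}.
\end{proof}

We state the missing ingredient intrinsically, because in Section \ref{sec:bern} it will be applied to a quotient of an immersed surface.

\begin{theorem}\label{th:abstract}
Let $\Sigma$ be a complete Riemannian surface with $\Area(B_R)=O(R^\alpha)$, $0\le\alpha<4$. Let $L=\Delta+P$ be a stable operator on $\Sigma$, with $P$ smooth. Let $\nu:\Sigma\to[-1,1]$ be a solution of $L\nu=0$ that satisfies \eqref{ineq} for some function $\omega\ge0$. Then
\begin{equation}\label{smallo}
\int_{B_R}\nu^2=o(R^2)\qquad\text{as }R\to\infty,
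\end{equation}
and $\nu/u$ is constant for every positive solution $u$ of $Lu=0$.
\end{theorem}

\begin{proof}
The idea is the following. The inequalities \eqref{ineq} make the negative powers of $|\nu|$ strictly subharmonic away from the zeros of $\nu$. This bounds the integral of $\nu^2$ by the Dirichlet energy of $\nu$ in the region $\{|\nu|<\ep\}$. On the other hand, if this energy were large, we could contradict stability by rounding off the corner of $|\nu|$.

In what follows, $\ep\in(0,\frac12]$, $\beta\in(0,1)$, and $\psi\ge0$ is a compactly supported Lipschitz function.

\medskip
\noindent{\bf Step 1:} \emph{Two pointwise inequalities.}
\medskip

If $|\nu|\le\frac12$, then \eqref{ineq} gives $\omega\le2|\nabla\nu|$ and $P\ge-2\omega$. So
\begin{equation}\label{near}
P\ge-4|\nabla\nu|\qquad\text{where }|\nu|\le\tfrac12 .
\end{equation}
If $\nu\neq0$, then \eqref{ineq} gives
\[
P+\frac{|\nabla\nu|^2}{\nu^2}\ge\omega^2+\Big(\frac{\omega}{|\nu|}-|\nu|\Big)^2,\qquad
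\frac\beta2\,\frac{|\nabla\nu|^2}{\nu^2}\ge\frac\beta2\Big(\frac{\omega^2}{\nu^2}-\omega^2\Big).
\]
The sum of the two right-hand sides is at least
\[
\frac\beta2\left[\frac{\omega^2}{\nu^2}+\Big(\frac{\omega}{|\nu|}-|\nu|\Big)^2\right]\ge\frac\beta4\,\nu^2 .
\]
Consequently,
\begin{equation}\label{far}
P+(1+\beta)\frac{|\nabla\nu|^2}{\nu^2}\ \ge\ \frac\beta2\,\frac{|\nabla\nu|^2}{\nu^2}+\frac\beta4\,\nu^2\qquad\text{where }\nu\ne0 .
\end{equation}

\medskip
\noindent{\bf Step 2:} \emph{An energy estimate in the almost vertical region.}
\medskip

Let $F(s)=|s|$ for $|s|\ge\ep$, and $F(s)=(s^2+\ep^2)/(2\ep)$ for $|s|\le\ep$. The function $\phi=F(\nu)$ is locally $C^{1,1}$. Stability, applied to $\phi\psi$, gives after an integration by parts
\begin{equation}\label{stab}
\int\psi^2\,\phi L\phi\le\int\phi^2|\nabla\psi|^2 .
\end{equation}
Almost everywhere we have $L\phi=F''(\nu)|\nabla\nu|^2+P\,\big(F(\nu)-\nu F'(\nu)\big)$. This vanishes almost everywhere on $\{|\nu|\ge\ep\}$, since $\nabla\nu=0$ almost everywhere on each level set of $\nu$. On $\{|\nu|<\ep\}$ we have $\frac12\le\phi/\ep\le1$, and \eqref{near} yields
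\[
\phi L\phi=\frac\phi\ep\Big(|\nabla\nu|^2+\frac{\ep^2-\nu^2}{2}\,P\Big)
\ge\frac\phi\ep\Big(|\nabla\nu|^2-2\ep^2|\nabla\nu|\Big)
\ge\frac14|\nabla\nu|^2-2\ep^4 .
\]
As $\phi^2\le\nu^2+\ep^2$, we obtain from \eqref{stab}
\begin{equation}\label{energy}
\int_{\{|\nu|<\ep\}}|\nabla\nu|^2\psi^2\le8\ep^4\int\psi^2+4\int(\nu^2+\ep^2)|\nabla\psi|^2 .
\end{equation}

\medskip
\noindent{\bf Step 3:} \emph{An integral estimate for the angle function.}
\medskip

Consider the Lipschitz function $G(s)=s\,\max\{|s|,\ep\}^{-2-\beta}$. Multiplying $L\nu=0$ by $G(\nu)\psi^2$ and integrating by parts, we get $\int I=0$, where
\[
I=\big(P\,\nu\,G(\nu)-G'(\nu)|\nabla\nu|^2\big)\psi^2-2\,G(\nu)\,\psi\,\langle\nabla\nu,\nabla\psi\rangle .
\]
Almost everywhere on $\{|\nu|\ge\ep\}$, by \eqref{far} and Young's inequality,
\begin{align*}
I&\ge|\nu|^{-\beta}\left[\Big(P+(1+\beta)\frac{|\nabla\nu|^2}{\nu^2}\Big)\psi^2-2\,\frac{|\nabla\nu|}{|\nu|}\,\psi\,|\nabla\psi|\right]\\
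&\ge|\nu|^{-\beta}\left[\frac\beta4\,\nu^2\psi^2-\frac2\beta|\nabla\psi|^2\right]
\ \ge\ \frac\beta4\,\nu^2\psi^2-\frac2\beta\,\ep^{-\beta}|\nabla\psi|^2 .
\end{align*}
On $\{|\nu|<\ep\}$, by \eqref{near},
\begin{align*}
I&\ge-\ep^{-2-\beta}\Big[\big(4\ep^2|\nabla\nu|+|\nabla\nu|^2\big)\psi^2+2\ep\,\psi\,|\nabla\nu|\,|\nabla\psi|\Big]\\
&\ge-\ep^{-2-\beta}\Big[4|\nabla\nu|^2\psi^2+2\ep^4\psi^2+\ep^2|\nabla\psi|^2\Big].
\end{align*}
We integrate these two inequalities and use \eqref{energy}. Since $\nu^2\le\ep^{2-\beta}$ on $\{|\nu|<\ep\}$, the result is
\begin{equation}\label{main}
\int\nu^2\psi^2\le C_\beta\,\ep^{2-\beta}\int\psi^2+C_\beta\,\ep^{-2-\beta}\int(\nu^2+\ep^2)|\nabla\psi|^2,
\end{equation}
where $C_\beta$ depends only on $\beta$.

\medskip
\noindent{\bf Step 4:} \emph{Proof of \eqref{smallo}.}
\medskip

Let $r$ be the distance to the center of the balls $B_R$, and take $\psi=e^{-r/R}$ with $R$ large. Then $|\nabla\psi|\le\psi/R$, and
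\[
\int\psi^2\le\sum_{j\ge0}e^{-2j}\Area\big(B_{(j+1)R}\big)\le CR^\alpha .
\]
By truncation and dominated convergence, \eqref{main} holds for this $\psi$. Choose $\ep$ so that $\ep^{2+\beta}=2C_\beta R^{-2}$; for large $R$ we have $\ep\le\frac12$. Then \eqref{main} becomes
\[
\int\nu^2\psi^2\le\Big(C_\beta\,\ep^{2-\beta}+\frac{\ep^2}2\Big)\int\psi^2+\frac12\int\nu^2\psi^2 .
\]
All these integrals are finite. Hence, for a constant $C$ independent of $R$,
\[
\int_{B_R}\nu^2\le C\,R^{\,\alpha-2\frac{2-\beta}{2+\beta}} .
\]
As $\alpha<4$, the exponent is smaller than $2$ if $\beta$ is small. This proves \eqref{smallo}.

\medskip
\noindent{\bf Step 5:} \emph{The quotient $\nu/u$ is constant.}
\medskip

This is the Liouville argument of \cite{BCN,AC}. The function $g=\nu/u$ satisfies $\Div(u^2\nabla g)=0$. Testing with $g\psi^2$ and using the Cauchy--Schwarz inequality, we get
\[
\int u^2|\nabla g|^2\psi^2\le4\int\nu^2|\nabla\psi|^2 .
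\]
Take $\psi=1$ on $B_R$, $\psi=0$ outside $B_{2R}$, and $|\nabla\psi|\le1/R$. By \eqref{smallo}, the right-hand side tends to zero as $R\to\infty$. So $g$ is constant, and Theorem \ref{th:abstract} is proved.
\end{proof}

\begin{corollary}\label{cor:min}
A properly embedded surface $\Sigma\subset\Nil$ is area-minimizing if and only if it is a vertical plane or an entire vertical minimal graph.
\end{corollary}

\begin{proof}
Let $\Sigma$ be area-minimizing. It is complete, minimal and stable, and we may assume that it contains the origin. Since $\Nil$ is simply connected, $\Sigma$ bounds a domain $E$. For almost every $R$, the surfaces $\Sigma\cap Q_R$ and $E\cap\partial Q_R$ have the same boundary. By \eqref{box},
\[
\Area(B_R)\le\Area(\Sigma\cap Q_R)\le\Area(\partial Q_R)\le CR^3,
\]
and Theorem \ref{th:stable} applies.

Conversely, a vertical plane or an entire vertical minimal graph is a leaf of a foliation of $\Nil$ by translates of itself. The unit normal of this foliation has zero divergence, so it calibrates the leaves.
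\end{proof}

\section{Horizontal minimal multigraphs}\label{sec:hor}

A multigraph has no a priori area bound, since it might cover the orbit space infinitely many times. In this section we exclude that possibility for $X=F_1$ and $H=0$. We use the coordinates $(w,x)$ and the projection $\pi$ of Section \ref{sec:inv}. Discs, segments and convexity in the $w$-plane are the Euclidean ones.

\begin{theorem}\label{th:graph}
A complete minimal $F_1$-multigraph $\Sigma$ is a graph $x=f(w)$ over a domain $\Omega$ that is $\R^2$, a half-plane or a strip. Moreover, $\Area(\Sigma\cap Q_R)\le CR^3$.
\end{theorem}

\begin{proof}
Orient $\Sigma$ so that $u=\langle F_1,N\rangle>0$. The map $\pi:\Sigma\to\R^2$ is a local diffeomorphism. By a \emph{section} we mean a continuous right inverse of it, defined on an open set. Two sections on a connected set coincide if they agree at one point.

For $p\in\Sigma$, let $d(p)\in(0,\infty]$ be the radius of the largest open disc centered at $\pi(p)$ that carries a section through $p$. If $d(p)=\infty$ for some $p$, the image of this section is open and closed in $\Sigma$, and $\Sigma$ is a graph over $\R^2$. Until the last paragraph of the proof we assume that $d$ is finite. Then $d$ is locally $1$-Lipschitz in the coordinates $w$.

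Fix $p\in\Sigma$. Let $D$ be the disc of center $\pi(p)$ and radius $d(p)$, let $\sigma:D\to\Sigma$ be the section through $p$, and put $f=x\circ\sigma$. By the maximality of $D$, there is $q\in\partial D$ such that $\sigma$ does not extend to the union of $D$ and any disc around $q$. Let $\ell$ be the tangent line of $\partial D$ at $q$. We choose Euclidean coordinates $(w_1,w_2)$ with
\[
q=0,\qquad \ell=\{w_1=0\},\qquad \pi(p)=(d(p),0).
\]
The next two assertions adapt to our situation the continuation argument of \cite[Section 3]{FGM} and \cite{HRS}.

\begin{assertion}\label{ass:limit}
Let $q_j\in D$ converge to $q$. Then $u(\sigma(q_j))\to0$, and the translates of $\Sigma$ by $x\mapsto x-f(q_j)$, pointed at $\sigma(q_j)$, converge smoothly to $\ell\times\R$.
\end{assertion}

\begin{proof}
The translated base points $(q_j,0)$ are bounded. Suppose that $u(\sigma(q_j))$ is bounded away from zero along a subsequence. By the uniform bounds of Section \ref{sec:limits}, there is a section through $\sigma(q_j)$ on a disc of fixed radius centered at $q_j$. It agrees with $\sigma$ on the intersection of this disc with $D$, which is convex. For large $j$ the disc contains $q$, a contradiction. So $u(\sigma(q_j))\to0$.

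By Lemma \ref{lem:limit} and Section \ref{sec:inv}, every subsequence has a further subsequence that converges to $\ell'\times\R$, for some line $\ell'$ through $q$. Suppose that $\ell'\neq\ell$. Then $\ell'$ contains a segment from $q$ to a point $q'\in D$ along which the distance to the center of $D$ has negative derivative. By the convergence, there are curves $\gamma_j$ in $\Sigma$, starting at $\sigma(q_j)$, whose projections converge in $C^1$ to this segment and along which $u\to0$ uniformly. For large $j$ the curve $\pi\circ\gamma_j$ stays in $D$, and so $\gamma_j=\sigma\circ\pi\circ\gamma_j$. Looking at the endpoints we find $u(\sigma(q'))=0$, which is impossible. Hence $\ell'=\ell$.
\end{proof}

\begin{assertion}\label{ass:collar}
For each $\rho>0$ there is a section on a rectangle $\{0<w_1<\delta,\ |w_2|<\rho\}$, $\delta>0$, that agrees with $\sigma$ at the points $(s,0)$ with $s>0$ small. Along this section, $|x|\to\infty$ as $w_1\to0$.
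\end{assertion}

\begin{proof}
Let $\gamma(s)=\sigma(s,0)$. By Assertion \ref{ass:limit}, as $s\to0$ the tangent plane of $\Sigma$ at $\gamma(s)$, written in the coordinates $(w_1,w_2,x)$, tends to $\{w_1=0\}$. Thus $|\partial_1f(s,0)|\to\infty$, and $f(s,0)$ is strictly monotone for small $s$. If it had a finite limit, $\gamma$ would have finite length near $s=0$. By completeness, $\gamma$ would then converge to a point of $\Sigma$ where $u=0$. So the limit is infinite. We assume that it is $+\infty$, the other case being symmetric. The end of $\gamma$ is then parametrized by $x\in(x_0,\infty)$.

By Assertion \ref{ass:limit}, for all small $s$ a neighborhood of $\gamma(s)$ in $\Sigma$ is a graph $w_1=v(w_2,x)$ over the rectangle
\[
|w_2|<2\rho,\qquad |x-f(s,0)|<1,
\]
and $\sup|v|\to0$ as $s\to0$. The curve $w_2=0$ of this graph is an arc of $\gamma$. Indeed, both curves pass through $\gamma(s)$, lie in the same regular level set of $w_2|_\Sigma$, and are parametrized by $x$. So, when two of the rectangles overlap, the corresponding maps into $\Sigma$ agree at one point of the overlap. They are local inverses of the projection $(w_2,x)$, and hence they agree on the whole overlap.

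We obtain in this way a piece of $\Sigma$ that is a graph $w_1=v(w_2,x)$ over a half-strip $\{|w_2|<2\rho,\ x\ge x_1\}$, with $v\to0$ as $x\to\infty$. Transversality to $F_1=\partial_x$ means that $v_x$ has no zeros. Since $v_x<0$ along $\gamma$, we have $v_x<0$ everywhere, and so $v>0$. Therefore the equation $w_1=v(w_2,x)$ can be solved for $x$ when $|w_2|\le\rho$ and
\[
0<w_1<\delta:=\min_{|w_2|\le\rho}v(w_2,x_1).
\]
The solution tends to $\infty$ as $w_1\to0$, and it defines the desired section.
\end{proof}

We say that a curve in $\Sigma$ is \emph{straight} if its projection is an affinely parametrized segment.

\begin{assertion}\label{ass:convex}
The function $d$ is concave along straight curves, and any two points of $\Sigma$ are joined by a straight curve.
\end{assertion}

\begin{proof}
Let $p'$ be close to $p$, and write $\pi(p')=(w_1',w_2')$. The segment $\{(s,w_2'):0<s\le w_1'\}$ lifts to $\Sigma$ from $p'$, first by means of $\sigma$ and then by means of the section of Assertion \ref{ass:collar}. The lift diverges as $s\to0$. So $d(p')\le w_1'$, with equality for $p'=p$. As $p$ was arbitrary, the continuous function $d$ is touched from above at every point by an affine function of $w$. This proves concavity.

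Fix $p_0\in\Sigma$, and let $\mathcal S$ be the set of endpoints of the straight curves that start at $p_0$. It is open, because $\pi$ is a local diffeomorphism. Let $p_j\in\mathcal S$ converge to $p_\infty\in\Sigma$. By concavity, there is $\delta_0>0$, independent of $j$, such that $d\ge\delta_0$ along the straight curve from $p_0$ to $p_j$. The sections on the discs of radius $\delta_0$ along this curve fit together into a section on the $\delta_0$-neighborhood of the segment $[\pi(p_0),\pi(p_j)]$. For large $j$, this convex set contains $\pi(p_\infty)$, and the section takes the value $p_\infty$ there. Thus $p_\infty\in\mathcal S$. So $\mathcal S$ is also closed, and $\mathcal S=\Sigma$.
\end{proof}

By Assertion \ref{ass:convex}, $\pi$ is injective on $\Sigma$ and $\Omega=\pi(\Sigma)$ is convex. So $\Sigma$ is a graph $x=f(w)$ over $\Omega$. By Assertion \ref{ass:collar}, the whole line $\ell$ lies in $\partial\Omega$. Hence $\Omega$ is a half-plane or a strip.

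It remains to bound the area. If $\Omega=\R^2$, apply Lemma \ref{lem:cal} with $U=\Nil$ and $t=x-f(w)$. Otherwise, first apply that lemma with $U=\Nil$ to the non-constant affine functions of $w$, whose level sets are minimal by Section \ref{sec:inv}. This gives $\Area((\ell'\times\R)\cap Q_R)\le\Area(\partial Q_R)$ for every line $\ell'$. Next apply it with $t=x-f(w)$ and $U=\Omega'\times\R$, where $\Omega'\subset\Omega$ is a closed half-plane or strip. Letting $\Omega'$ exhaust $\Omega$, we get
\[
\Area(\Sigma\cap Q_R)\le3\Area(\partial Q_R)\le CR^3 .
\]
This finishes the proof of Theorem \ref{th:graph}.
\end{proof}

\section{A Bernstein theorem for Killing multigraphs}\label{sec:bern}

For the remaining Killing fields and mean curvatures, we will see that the limit surfaces of Lemma \ref{lem:limit} do not exist. This rests on a second application of Theorem \ref{th:abstract}.

\begin{lemma}\label{lem:invariant}
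Let $\Sigma_\infty$ be a complete $H$-surface in $\Nil$ that carries a positive solution of its Jacobi equation. Assume that it is everywhere tangent to a Killing field $X$ that has no zeros on $\Sigma_\infty$. Then $H=0$, and $\Sigma_\infty$ is a vertical plane or an entire vertical graph.
\end{lemma}

\begin{proof}
The field $X$ restricts to a complete Killing field of $\Sigma_\infty$. Let $\gamma(s)$, $s\in\R$, be a unit speed geodesic of $\Sigma_\infty$ that is orthogonal to $X$ at one point, and hence at all points. The map $(s,t)\mapsto\varphi_t(\gamma(s))$ is a local isometry from the complete surface
\[
\big(\R^2,\ ds^2+m(s)^2dt^2\big),\qquad m(s)=|X(\gamma(s))|,
\]
to $\Sigma_\infty$. So it is a covering map. The lifts of $\nu$, $P$ and $\omega$ depend only on $s$. The lifted Jacobi operator is stable, because the positive solution also lifts.

Use the test functions $\phi(s)\chi(t/n)$, where $\phi$ and $\chi\not\equiv0$ are smooth and compactly supported. Dividing by $n$ and letting $n\to\infty$, we get
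\[
\int_\R\big(\phi'^2-P\phi^2\big)\,m\,ds\ge0 .
\]
Applying this for each fixed $t$, we see that $\Delta+P$ is stable on the complete cylinder $\R\times(\R/\Z)$. So it has a positive solution there. By \eqref{normX} we have $m(s)\le C(1+s^2)$, and the cylinder has at most cubic area growth. By Lemma \ref{lem:ineq} and Theorem \ref{th:abstract}, $\nu$ vanishes everywhere or nowhere. Lemma \ref{lem:dich} completes the proof.
\end{proof}

\begin{theorem}\label{th:killing}
Let $\Sigma$ be a complete $H$-surface in $\Nil$ transverse to a Killing field $X$. Then $H=0$, and $\Sigma$ is a vertical plane or an entire vertical graph. If $X=F_1$, then $\Sigma$ is a plane $x=ay+b$ or one of the graphs \eqref{examples}. If $X=F_4+a\xi$, then $a\ne0$ and $\Sigma$ is a surface $z={\rm const}$.
\end{theorem}

\begin{proof}
For $X=\xi$ this is Theorem \ref{th:known}. So let $X=F_1$ or $X=F_4+a\xi$, and orient $\Sigma$ so that $u=\langle X,N\rangle>0$.

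\begin{assertion}\label{ass:entire}
Assume that $H\neq0$ or that $X=F_4+a\xi$. Then the map
\[
\Phi:\Sigma\times\R\to\Nil,\qquad\Phi(p,t)=\varphi_t(p),
\]
is a diffeomorphism.
\end{assertion}

\begin{proof}
We claim that, for each compact set $K\subset\Nil$, there is $\delta>0$ such that
\begin{equation}\label{lower}
u(p)\ge\delta\qquad\text{whenever }\Phi(p,t)\in K\text{ for some }t .
\end{equation}
If not, Lemma \ref{lem:limit} provides a limit surface $\Sigma_\infty$ tangent to $X$. For $X=F_1$ and $H\ne0$ this contradicts Lemma \ref{lem:invariant}. So let $X=F_4+a\xi$.

Suppose that $X$ vanishes at a point of $\Sigma_\infty$. Then $a=0$, and the point lies on the $z$-axis. The tangent plane of $\Sigma_\infty$ there is invariant under the rotations $\varphi_t$, so it is transverse to the axis. Hence the surfaces $\varphi_{t_j}(\Sigma)$ meet the axis for large $j$. This is impossible, as they are transverse to $X$ and $X$ vanishes on the axis.

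Thus Lemma \ref{lem:invariant} applies, and $\Sigma_\infty$ is a vertical plane or an entire vertical graph. No vertical plane is tangent to $X$, because $X$ projects to a rotation of the $(x,y)$-plane. An entire vertical graph meets the $z$-axis at a point where $X=a\xi$, and this vector is tangent to the graph only if it is zero. We have just excluded this, and so \eqref{lower} holds.

Since $u>0$, the map $\Phi$ is a local diffeomorphism. Let $(p(s),t(s))$ be a curve whose image $\gamma$ under $\Phi$ has finite length. Then $\gamma$ lies in a compact set $K$, and $\gamma'=d\varphi_t(p'+t'X)$. Taking the component normal to $\Sigma$ and using \eqref{lower}, we get
\[
|t'|\le|\gamma'|/\delta,\qquad|p'|\le|\gamma'|+|t'|\,\max_K|X| .
\]
So the curve has finite length in the complete product $\Sigma\times\R$. This shows that the metric pulled back by $\Phi$ is complete. Hence $\Phi$ is a covering map of the simply connected space $\Nil$, and therefore a diffeomorphism.
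\end{proof}

In the situation of Assertion \ref{ass:entire}, the parameter $t$ is a smooth function on $\Nil$ without critical points, and its level sets are the surfaces $\varphi_t(\Sigma)$. The unit field $\nabla t/|\nabla t|$ has divergence $-2H$. So $2|H|\,{\rm Vol}(Q_R)\le\Area(\partial Q_R)$ for all $R$, and $H=0$ by \eqref{box}. Lemma \ref{lem:cal} then gives
\[
\Area(\Sigma\cap Q_R)\le CR^3 .
\]
In the remaining situation, $H=0$ and $X=F_1$, the same bound is given by Theorem \ref{th:graph}.

In all cases $\Sigma$ is therefore a complete stable minimal surface with at most cubic area growth. By Theorem \ref{th:stable}, it is a vertical plane or an entire vertical graph, and $\nu/u$ is constant.

Suppose that $\nu\equiv0$, so that $\Sigma$ is a vertical plane. A rotation field of $\R^2$ is tangent to any given line at some point, so $X=F_1$. By transversality, $\Sigma$ has an equation $x=ay+b$.

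Otherwise $\Sigma$ is an entire vertical graph, and $u=c\nu$ for a constant $c\ne0$. This means that $\Sigma$ is tangent to $X-c\xi$. If $X=F_1$, the isometry \eqref{iso} takes $\Sigma$ to an entire vertical minimal graph tangent to $F_1$. By Section \ref{sec:inv}, $\Sigma$ is given by $\zeta+cx=a\,h(y-c)+b$, which is \eqref{examples}.

If $X=F_4+a\xi$, tangency at the point where $\Sigma$ meets the $z$-axis gives $a=c\neq0$. So $\Sigma$ is tangent to $F_4$, and it is a rotational graph $z=g(r)$, with $r^2=x^2+y^2$. For such graphs, minimality says that
\[
\frac{r\,g'}{\sqrt{1+r^2/4+g'^2}}
\]
is constant. This quantity vanishes at $r=0$, and so $g$ is constant. The proof is complete.
\end{proof}

Every surface listed in Theorem \ref{th:killing} is complete, minimal and transverse to the corresponding field. An entire $F_1$-graph is properly embedded, and hence complete. So the Corollary of the introduction follows by solving \eqref{examples} for $x$.

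\end{document}
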